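\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathbb W}
\newcommand{\I}{\mathcal I}
\renewcommand{\P}{\mathbb P}
\renewcommand{\d}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\preceq}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{[\![#1]\!]}

\title{\bf Exact Limits in $p$-Wasserstein Distance for Empirical Measures of Diffusion Processes in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu_T$ be the empirical measure of a (non-symmetric, reflecting) diffusion process on a compact connected $d$-dimensional Riemannian manifold, and let $\mu$ be its invariant measure. We identify the limit of the renormalized distance $\W_p(\mu_T,\mu)$ for every $d\ge1$ and every $p\in[1,\infty)$. All moments converge, uniformly in the initial distribution, and the boundary need not be convex. For $d\le3$ the limit is a negative Sobolev norm of a Gaussian field. For $d\ge4$ it is deterministic, and is given by a martingale control problem when $d=4$ and by the stationary transport cost of Brownian interlacements when $d\ge5$. This proves the conjectures of Trevisan--Wang--Zhu and, for $p\ge1$, the conjecture of Mariani--Trevisan on the exact constant.
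\end{abstract}

\section{Introduction}

The order of magnitude of the Wasserstein distance between the empirical measure of a diffusion and its equilibrium is by now well understood, see \cite{WZ,Wa,WWZ}. The renormalized limit is known only in a few cases. In this paper we determine it for all dimensions and all exponents $p\in[1,\infty)$.

Let $M$ be a $d$-dimensional compact connected Riemannian manifold, possibly with a $C^2$ boundary, with distance $\rho$ and volume measure $\d x$. Let $V\in C^2(M)$ be such that $\mu=\e^V\d x$ is a probability measure, and let $Z$ be a $C^1$ vector field with $\mu(Zf)=0$ for all $f\in C^1(M)$. We consider the diffusion $X_t$ generated by
$$L=\hat L+Z,\qquad \hat L=\Delta+\nabla V,$$
with reflection at $\partial M$, and its empirical measure $\mu_T=\frac1T\int_0^T\delta_{X_t}\d t$. We write $\mathscr P$ for the set of probability measures on $M$, and $\E^\nu$ for the expectation when $X_0$ has law $\nu\in\mathscr P$. For two measures of equal mass, $\W_p^p$ is the infimum of $\int\rho^p\d\pi$ over their couplings $\pi$. Let $(\lambda_i,\phi_i)_{i\ge1}$ be the positive (Neumann) eigenvalues and orthonormal eigenfunctions of $-\hat L$ in $L^2(\mu)$, and put
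$$\psi_i(T)=\sqrt T\mu_T(\phi_i),\quad \Xi(T)=\sum_{i\ge1}\frac{\psi_i(T)^2}{\lambda_i},\quad
\gamma_d(T)=\begin{cases}T^{-1/2},&d\le3,\\ T^{-1/2}\sqrt{\log T},&d=4,\\ T^{-1/(d-2)},&d\ge5.\end{cases}$$
The following results are known.
\begin{itemize}
\item Wang, Wu and Zhu \cite[Theorem 1.1]{WWZ} proved that
\begin{equation}\label{rate}
\big(\E^\nu[\W_p^q(\mu_T,\mu)]\big)^{1/q}\asymp\gamma_d(T),\qquad q\in(0,\infty),
\end{equation}
uniformly over $\nu$ with density bounded in some $L^k(\mu)$, $k>1$. The estimate is uniform over $\mathscr P$ provided $p\le\frac{2d}{(d-2)^+}\vee\frac{d(d-2)}2$.
\item The same theorem gives $T\W_2^2(\mu_T,\mu)-\Xi(T)\to0$ in $L^q$ when $d\le3$ and $\partial M$ is empty or convex. For $d=3$ this requires an initial density in $L^k(\mu)$. On the torus of dimension $d\le3$, a limit law for $\W_1$ is due to Deo \cite{Deo}.
\item For $d=4$ and $\partial M=\emptyset$, Trevisan, Wang and Zhu \cite{TWZ} showed that $\frac T{\log T}\E^\nu[\W_2^2(\mu_T,\mu)]\to\frac{{\rm vol}(M)}{8\pi^2}$.
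\item For Brownian motion on the flat torus and $d\ge5$, Mariani and Trevisan \cite{MT} bounded $\limsup_T T^{p/(d-2)}\E^\mu[\W_p^p(\mu_T,\mu)]$ by a constant defined through Brownian interlacements.
\end{itemize}
It is conjectured in \cite[Section 1]{TWZ} that \eqref{rate} holds from every starting point for every $p\in[1,\infty)$, and that $\gamma_d(T)^{-p}\E^\nu[\W_p^p(\mu_T,\mu)]$ always converges. It is conjectured in \cite[Section 1.3]{MT} that the interlacement bound is sharp, that it extends to weighted manifolds, and that the cost concentrates for every $p$. Our main result answers these questions for $p\ge1$. The Gaussian field $\mathcal G$, the norm $\|\cdot\|_{-1,p}$ and the universal constants $\kappa_p,c_{d,p}\in(0,\infty)$ are defined in Section 2.

\begin{thm}\label{T1}
Let $p\in[1,\infty)$ and $q\in(0,\infty)$. The following limits hold as $T\to\infty$, uniformly in $\nu\in\mathscr P$.
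\begin{enumerate}
\item[$(1)$] If $d\le3$, then $\sqrt T\,\W_p(\mu_T,\mu)$ converges in law to $\|\mathcal G\|_{-1,p}$, and
$$\E^\nu\big|\sqrt T\,\W_p(\mu_T,\mu)\big|^q\to\E\|\mathcal G\|_{-1,p}^q\in(0,\infty),\qquad \E^\nu\big|T\W_2^2(\mu_T,\mu)-\Xi(T)\big|^q\to0 .$$
\item[$(2)$] If $d=4$, then
$$\E^\nu\bigg|\sqrt{\frac T{\log T}}\,\W_p(\mu_T,\mu)-\frac{\kappa_p}{\sqrt{8\pi^2}}\Big(\int_M\e^{(1-\frac p2)V}\d x\Big)^{1/p}\bigg|^q\to0 .$$
\item[$(3)$] If $d\ge5$, then
$$\E^\nu\bigg|T^{\frac1{d-2}}\,\W_p(\mu_T,\mu)-\Big(c_{d,p}\int_M\e^{(1-\frac p{d-2})V}\d x\Big)^{1/p}\bigg|^q\to0 .$$
\end{enumerate}
In particular, \eqref{rate} holds uniformly over $\mathscr P$ for all $d,p,q$.
\end{thm}

Since $\kappa_2=1$, assertion (2) contains the constant of \cite{TWZ}. Remark \ref{cube} shows that $c_{d,p}$ is the constant of \cite{MT}. We do not treat $p<1$, $p=\infty$, or the abstract length spaces of \cite{Wa,WWZ}, and we obtain no rate for the error.

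Several ideas come from earlier work. Heat regularization followed by a flux estimate goes back to \cite{AST,Le,WZ}, and the linearization of $\W_p$ by a dual Sobolev norm is used for smoothed i.i.d.\ samples in \cite{GKNR}. For $d=4$, the constant $\kappa_p$ is the four-dimensional version of the variational martingale problem that Armegioiu, Goldman, Grotto and Trevisan \cite{AGGT} introduced for i.i.d.\ matching on the two-dimensional torus. They also use M\"uller's truncation \cite{Mu} at $p=1$. Their proof passes through Gaussian replacement and Wiener chaos on the torus; we instead build competitors directly from the path, by a local construction that works on any manifold.

For $d\ge5$ we use the stationary transport cost of Huesmann and Sturm \cite{HS}. Our lower bound is a compactness argument in the spirit of Huesmann and Wachtel \cite{HW}, who identified that cost with the cost on large cubes when the boundary acts as a reservoir. The difficulty is the matching upper bound, because subadditivity \cite{GT,MT} produces the cost on cubes without reservoir. For Poisson points the two costs are known to agree when $p=2$ \cite{HGT}, and the case $p\ne2$ is left open in \cite{HW}. Our new step is Lemma \ref{key}: when cubes are replaced by Gaussian windows, the mass defect of a localized stationary coupling oscillates rapidly, and can be repaired at negligible cost.

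Section 2 defines the limits and states the four results from which Theorem \ref{T1} follows. Section 3 contains the common estimates, and Sections 4--6 contain the proofs.

\section{Main results}

\subsection{The framework}

A limit is uniform in $\nu$ if it holds along every sequence $T\to\infty$ with arbitrary initial laws $\nu_T$. We fix such a sequence, with $T\ge3$, and write $\P,\E$ for the corresponding probability and expectation. The notation $A\les B$ means $A\le CB$ with $C$ independent of $T$ and $\nu_T$. We write $\|\cdot\|_k$ for the norm of $L^k(\P)$, $\|\cdot\|_{L^k}$ for that of $L^k(\mu)$, and $\tn{\cdot}_k$ for that of $L^k(\P\times\mu)$. Estimates involving $k$ hold for every $k\in[1,\infty)$, and $p'=p/(p-1)$.

For a linear functional $\sigma$ on Lipschitz functions that vanishes on constants, let
$$\|\sigma\|_{-1,p}=\sup\{\sigma(\phi):\|\nabla\phi\|_{L^{p'}}\le1\}.$$
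A vector field $J$ is a \emph{flux} for $\sigma$ if $\sigma(\phi)=\mu(\ip J{\nabla\phi})$ for all Lipschitz $\phi$. A flux for $0$ is called divergence free.

Let $P_t,\hat P_t$ be the semigroups of $L,\hat L$, with kernels $p_t,\hat p_t$ relative to $\mu$. Let $g_t(z)=(4\pi t)^{-d/2}\e^{-|z|^2/4t}$ on $\R^d$. We use three classical facts, which follow from the Gaussian bound \cite{Da}, parabolic $C^{1,\alpha}$ estimates \cite{Li}, the spectral gap, and the parametrix construction \cite{Fr}:
\begin{align}
p_t(x,y)+\hat p_t(x,y)+\sqrt t\,|\nabla_x\hat p_t(x,y)|&\le Ct^{-d/2}\e^{-\rho(x,y)^2/Ct},&&t\le1,\label{H1}\\
|p_t(x,y)-1|+|\hat p_t(x,y)-1|+|\nabla_x\hat p_t(x,y)|&\le C\e^{-t/C},&&t\ge1,\label{H2}\\
\e^{V(x)}s^dp_{s^2t}(\exp_xsz,\exp_xsz')&\to g_t(z-z'),&&s\to0.\label{H3}
\end{align}
In \eqref{H3}, $x$ is an interior point and $T_xM$ is identified with $\R^d$. The convergence is locally uniform in $t>0,z,z'$, and it also holds for $\hat p_t$ and its first derivatives in $z$.

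Finally, we fix an open set $O\subset M\setminus\partial M$ of full measure with a smooth orthonormal frame $e_1,\dots,e_d$, for instance a disjoint union of coordinate patches. The frame identifies $T_xM$ with $\R^d$ for $x\in O$.

\subsection{Upper bound estimate}

\begin{thm}\label{TU}
For all $d\ge1$ and $p,k\in[1,\infty)$, $\|\W_p(\mu_T,\mu)\|_k\les\gamma_d(T)$.
\end{thm}

\subsection{The limit for $d\le3$}

Let $\mathcal G$ be the centered Gaussian field, indexed linearly by Lipschitz functions, with
$$\E\,\mathcal G(h)^2=2\int_0^\infty\mu\big(h\,P_t(h-\mu(h))\big)\d t .$$

\begin{thm}\label{TL}
Let $d\le3$ and $p\in[1,\infty)$. Then $\mathcal G$ has a version with a flux in $L^p$, and $\sqrt T\|\mu_T-\mu\|_{-1,p}$ is bounded in every $L^k(\P)$ and converges in law to $\|\mathcal G\|_{-1,p}$. Moreover,
$$\sqrt T\big(\W_p(\mu_T,\mu)-\|\mu_T-\mu\|_{-1,p}\big)\to0\quad\text{in probability},$$
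and $T\|\mu_T-\mu\|_{-1,2}^2=\Xi(T)$.
\end{thm}

\subsection{The limit for $d=4$}

Let $\varsigma$ be the uniform probability measure on $S^3$, whose generic point is $\theta$. Let $B$ be a cylindrical Brownian motion on the odd functions in $L^2(\varsigma)$. Its increments $B_I(a)$ over intervals $I\subset[0,1]$ are centered Gaussian with
$$\E[B_I(a)B_{I'}(a')]=|I\cap I'|\,\varsigma(aa').$$
It acts componentwise on $\R^4$-valued functions. An \emph{elementary integral} is a random vector
\begin{equation}\label{elem}
F\big(B_{I_1}(a_1),\dots,B_{I_n}(a_n)\big)B_I(y),\qquad I=[s,t]\subset[0,1),\quad I_i\subset[0,s],
\end{equation}
where $F\in C_b^\infty(\R^n)$, and $a_i:S^3\to\R$ and $y:S^3\to\R^4$ are smooth and odd. Let $\mathcal S_\perp$ and $\mathcal S_\parallel$ be the linear spans of the elementary integrals with $y(\theta)\perp\theta$ and $y(\theta)\parallel\theta$, respectively. Define
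$$G=B_{[0,1]}(\theta),\qquad \kappa_p=\inf_{U\in\mathcal S_\perp}\|G+U\|_p .$$

\begin{thm}\label{TC}
Let $d=4$ and $p\in[1,\infty)$. Then $\kappa_p\in(0,\infty)$, $\kappa_2=1$, and
$$\sqrt{8\pi^2}\,\gamma_4(T)^{-1}\W_p(\mu_T,\mu)\to\kappa_p\,\mu(\e^{-pV/2})^{1/p}\quad\text{in probability}.$$
\end{thm}

\subsection{The limit for $d\ge5$}

Let $\mathsf g=\int_0^\infty g_t\,\d t$, and let $\I$ be the occupation measure of Brownian interlacements on $\R^d$, normalized to have generator $\Delta$ and unit intensity. We use only its Laplace functional \cite[Section 2]{Sz}: for bounded integrable $f$ with $\|\mathsf g*|f|\|_\infty<1$,
\begin{equation}\label{lap}
\log\E\,\e^{\I(f)}=\sum_{n\ge1}b_n(f),\qquad b_n(f)=\int\prod_{i=1}^nf(z_i)\prod_{i=1}^{n-1}\mathsf g(z_i-z_{i+1})\,\d z_1\cdots\d z_n .
\end{equation}
Thus the law of $\I$ is invariant under translations and under $z\mapsto-z$. It is mixing, because $b_n(f+f'(\cdot-a))\to b_n(f)+b_n(f')$ as $|a|\to\infty$.

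A \emph{stationary coupling} is a random Radon measure $\Pi$ on $\R^d\times\R^d$ whose law is invariant under diagonal translations, whose first marginal is distributed as $\I$, and whose second marginal is Lebesgue measure. Its displacement law is the probability measure $\mathsf q$ on $\R^d$ determined by
\begin{equation}\label{camp}
\E\int\Psi(y,z-y)\,\Pi(\d z,\d y)=\iint\Psi(y,a)\,\mathsf q(\d a)\,\d y,\qquad\Psi\ge0 .
\end{equation}
Its cost is $\int|a|^p\mathsf q(\d a)$, and $c_{d,p}$ is the infimum of the costs of all stationary couplings.

\begin{thm}\label{TH}
Let $d\ge5$ and $p\in[1,\infty)$. Then $c_{d,p}\in(0,\infty)$ and
$$T^{\frac p{d-2}}\W_p^p(\mu_T,\mu)\to c_{d,p}\,\mu\big(\e^{-pV/(d-2)}\big)\quad\text{in }L^1(\P).$$
\end{thm}

Theorem \ref{T1} follows from Theorems \ref{TL}--\ref{TH}, since Theorem \ref{TU} provides uniform integrability of all powers. In (1) the limit is positive because $\mathcal G(\phi_1)$ is non-degenerate.

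\section{Preparations}

We begin with a moment inequality that does not depend on the initial law. Put
$$\Gamma(x,y)=1+\int_0^\infty|p_t(x,y)-1|\,\d t,\qquad\Gamma h(x)=\int_M\Gamma(x,y)|h(y)|\,\mu(\d y).$$
Both marginal integrals of $\Gamma$ are bounded, and $\Gamma\les\rho^{2-d}$ when $d\ge3$.

\begin{lem}\label{mom}
For bounded measurable $h$,
$$\|(\mu_T-\mu)(h)\|_k\les T^{-1/2}\mu(|h|\Gamma h)^{1/2}+T^{-1}\|\Gamma h\|_\infty .$$
\end{lem}

\begin{proof}
Since $\Gamma h\ge\mu(|h|)$, centering $h$ increases the right side by at most a constant factor. So let $\mu(h)=0$. Then $|\int_0^tP_sh\,\d s|\le\Gamma h$ for all $t$. Also $\E^x\int_0^tf(X_s)\d s\le t\mu(f)+\Gamma f(x)$ for $f\ge0$. By the Markov property,
$$\E^x\Big(\int_0^th(X_s)\d s\Big)^2\le2\E^x\int_0^t(|h|\Gamma h)(X_s)\,\d s\le2t\mu(|h|\Gamma h)+2\|\Gamma h\|_\infty^2 .$$
The function $u=\int_0^\infty P_sh\,\d s$ is continuous with $|u|\le\Gamma h$, and $N_t=u(X_t)-u(X_0)+\int_0^th(X_s)\d s$ is a continuous martingale. Applying the last bound from time $t$ gives
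$$\E\big(\langle N\rangle_T-\langle N\rangle_t\,\big|\,\mathscr F_t\big)\le A:=4T\mu(|h|\Gamma h)+12\|\Gamma h\|_\infty^2,\qquad t\le T.$$
The energy inequality for increasing processes yields $\E\langle N\rangle_T^n\le n!A^n$. The Burkholder--Davis--Gundy (BDG) inequality finishes the proof.
\end{proof}

We record two consequences. Let $s\in(0,1]$ and $\delta_s=(Ts^{(d\vee3)-2})^{-1/2}$. If $\|h\|_{L^1}\le1$ and $\|h\|_\infty\le s^{-d}$, then $\|P_t|h|\|_\infty\les s^{-d}\wedge t^{-d/2}$ for $t\le1$. Hence $\|\Gamma h\|_\infty\les s^{2-(d\vee3)}$, and
\begin{equation}\label{bump}
\|(\mu_T-\mu)(h)\|_k\les\delta_s+\delta_s^2 .
\end{equation}
Next let $d=4$, $x\in M$, $\rho_x=\rho(x,\cdot)$ and $T^{-1/2}\le s\le R\le1$. Then
\begin{equation}\label{four}
\sqrt T\|(\mu_T-\mu)(h)\|_k\les\begin{cases}
R+T^{-1/2}\log T,&|h|\le(\rho_x+s)^{-2}(1+\rho_x/R)^{-2},\\
\sqrt{\log T},&|h|\le(\rho_x+s)^{-3},\\
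s^{3-\beta},&|h|\le(\rho_x+s)^{-\beta},\ \beta\in\{4,5\}.
\end{cases}
\end{equation}
Indeed, in the second case $\Gamma h\les(\rho_x+s)^{-1}$. In the other two cases $\mu(|h|\Gamma h)\les\|h\|_{L^{4/3}}^2$ by the Hardy--Littlewood--Sobolev inequality, while $\|\Gamma h\|_\infty$ is $O(\log T)$ and $O(s^{2-\beta})$, respectively. Taking $R=1$, the first case covers every $h$ with $|h|\les(\rho_x+s)^{-2}$.

We also need two standard transport inequalities. The first is a form of the Benamou--Brenier bound, and its last assertion is essentially Ledoux's inequality \cite{Le}.

\begin{lem}\label{tr}
\begin{enumerate}
\item[$(1)$] Let $m$ be $\mu$ or the Gaussian measure $g_1\d z$ on $\R^d$. Fluxes and norms are taken relative to $m$, with bounded Lipschitz test functions. Let $fm$ be a probability measure with finite $p$-th moment, and let $j\in L^p(m)$ be a flux for $(f-1)m$. Then
\begin{equation}\label{BB}
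\W_p(fm,m)\le\int_0^1\big\|(1-\tau+\tau f)^{-1/p'}j\big\|_{L^p(m)}\d\tau\le p\|j\|_{L^p(m)}.
\end{equation}
Moreover, $\W_p(fm,m)\le p\|(f-1)m\|_{-1,p}$.
\item[$(2)$] Let $p>1$, $0<\alpha\le1\wedge(p-1)$ and $\phi\in C^1(M)$. If $[\,\cdot\,]_\alpha$ denotes the H\"older seminorm, then for $\nu\in\mathscr P$,
$$(\nu-\mu)(\phi)\le\|\nabla\phi\|_{L^{p'}}\W_p(\nu,\mu)+\big[|\nabla\phi|\big]_\alpha\W_p(\nu,\mu)^{1+\alpha}.$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $p=1$ this is Kantorovich duality. Let $p>1$, put $f_\tau=1-\tau+\tau f$, and let $a(\tau)$ be the integrand in \eqref{BB}. The Hopf--Lax semigroup $Q_t$ for the cost $\rho^p/p$ satisfies $\partial_tQ_t\phi+|\nabla Q_t\phi|^{p'}/p'\le0$ a.e., see \cite[Chapter 22]{Vi}. For an increasing Lipschitz bijection $\tau(t)$ of $[0,1]$, Young's inequality gives
$$m(fQ_1\phi)-m(\phi)\le\int_0^1m\Big(\tau'\ip j{\nabla Q_t\phi}-\frac{f_{\tau}}{p'}|\nabla Q_t\phi|^{p'}\Big)\d t\le\frac1p\int_0^1(\tau'a(\tau))^p\d t .$$
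The supremum of the left side over $\phi$ is $\W_p^p/p$. Choose $\tau'(a(\tau)+\eps)$ constant and let $\eps\to0$. This proves the first inequality, and the second follows from $f_\tau\ge1-\tau$. For the last assertion, the Hahn--Banach theorem provides a flux of norm $\|(f-1)m\|_{-1,p}$.

(2) Integration along a shortest curve gives
$$\phi(x)-\phi(y)\le\rho(x,y)|\nabla\phi|(y)+[|\nabla\phi|]_\alpha\,\rho(x,y)^{1+\alpha}.$$
Integrate against an optimal coupling and apply H\"older's inequality.
\end{proof}

For $s\in(0,1]$, let $\mu_{T,s}=\mu_T\hat P_{s^2}$. Its density is $f_s(x)=\mu_T(\hat p_{s^2}(x,\cdot))$, and
\begin{equation}\label{flux}
J_s(x)=\nabla(-\hat L)^{-1}(f_s-1)(x)=\int_{s^2}^\infty(\mu_T-\mu)\big(\nabla_x\hat p_t(x,\cdot)\big)\d t
\end{equation}
is a flux for $\mu_{T,s}-\mu$. By \eqref{H1} and \eqref{bump},
\begin{equation}\label{smooth}
\W_p(\mu_T,\mu_{T,s})\les s,\qquad\tn{f_s-1}_k\les\delta_s+\delta_s^2 .
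\end{equation}

\section{Proofs of Theorem \ref{TU} and Theorem \ref{TL}}

From now on,
$$r=T^{-2/3}\ \ (d\le3),\qquad r=T^{-1/2}(\log T)^{1/4}\ \ (d=4),\qquad r=\ell:=T^{-1/(d-2)}\ \ (d\ge5).$$
For $d\le4$ we have $r=o(\gamma_d(T))$ and $\delta_r\to0$. So \eqref{smooth} allows us to replace $\mu_T$ by $\mu_{T,r}$ in the limit theorems, and $f_r\to1$ in $L^1(\mu)$ in probability.

\begin{proof}[Proof of Theorem \ref{TU}]
In \eqref{flux}, apply \eqref{bump} to $\sqrt t\,\nabla_x\hat p_t(x,\cdot)$ for $t\le1$, and use \eqref{H2} and Lemma \ref{mom} for $t\ge1$. This gives
$$\sup_x\|J_s(x)\|_k\les T^{-1/2}+\int_s^1(\delta_\tau+\delta_\tau^2)\,\d\tau .$$
For $d\le3$ and $s=r$ the right side is $O(T^{-1/2})$. For $d\ge5$ we obtain
\begin{equation}\label{large}
\sup_x\|J_{\Lambda\ell}(x)\|_k\les\ell\Lambda^{2-d/2},\qquad1\le\Lambda\le\ell^{-1}.
\end{equation}
For $d=4$ we use \eqref{four} instead, since $\int_{r^2}^\infty|\nabla_x\hat p_t(x,\cdot)|\d t\les(\rho_x+r)^{-3}$. In all cases
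\begin{equation}\label{Jr}
\sup_x\|J_r(x)\|_k\les\gamma_d(T).
\end{equation}
We may assume $k\ge p$. Then \eqref{smooth} and \eqref{BB} give $\|\W_p(\mu_T,\mu)\|_k\les r+\tn{J_r}_k\les\gamma_d(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TL}]
(a) \emph{Removing the regularization.} For $s/2\le s'\le s\le1$, \eqref{bump} and \eqref{H1} give
$$\sqrt T\tn{J_s-J_{s'}}_{2k}\les s^{1/2}+T^{-1/2},\qquad\sqrt T\tn{J_s-J_{s'}}_1\les\sqrt T\,s .$$
If $s\ge1/T$, the first bound is $O(s^{1/2})$. If $s<1/T$, the first is $O(1)$ and the second is $O(s^{1/2})$. Interpolating and summing over dyadic scales, we see that $J_0=\lim_{s\to0}J_s$ exists and
\begin{equation}\label{J0}
\sqrt T\tn{J_s-J_0}_k\les s^{1/(4k)} .
\end{equation}
The field $J_0$ is a flux for $\mu_T-\mu$. Hence $\|\mu_T-\mu\|_{-1,p}=N_p(J_0)$, where
$$N_p(J)=\sup\{\mu(\ip J{\nabla\phi}):\|\nabla\phi\|_{L^{p'}}\le1\}$$
is a seminorm dominated by $\|J\|_{L^p}$. The moment bound follows from \eqref{Jr} and \eqref{J0}. Since $J_0$ belongs to the closed span of the $\nabla\phi_i$ in $L^2$, we also get $TN_2(J_0)^2=\Xi(T)$.

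(b) \emph{Convergence in law.} For fixed $s>0$,
$$\sqrt TJ_s=\sum_{i\ge1}\lambda_i^{-1}\e^{-\lambda_is^2}\psi_i(T)\nabla\phi_i .$$
Writing $\phi_i=\e^{\lambda_is^2/4}\hat P_{s^2/4}\phi_i$ shows that $\|\phi_i\|_\infty+\|\nabla\phi_i\|_\infty\le C_s\e^{\lambda_is^2/4}$. Lemma \ref{mom} gives $\|\psi_i(T)\|_k\les\|\phi_i\|_\infty$. So the series converges in $\tn{\cdot}_p$, uniformly in $T$.

By the central limit theorem \cite{Wu}, $\sqrt T(\mu_T-\mu)$ converges to $\mathcal G$ in finite-dimensional distributions in the stationary case. The same holds for arbitrary $\nu_T$, because by \eqref{H2} the law of $X_{\log T}$ tends to $\mu$ in total variation. Thus $\sqrt TJ_0$ is approximated, uniformly in $T$, by finite sums that converge in law. It therefore converges in law in $L^p$ to some $\mathcal J$, and $h\mapsto\mu(\ip{\mathcal J}{\nabla h})$ is a version of $\mathcal G$. By \eqref{J0}, $\sqrt TJ_r$ has the same limit.

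(c) \emph{Linearization.} By (a), (b) and Skorokhod's representation, it remains to prove a deterministic statement. Let $\eps_n\to0$, let $f_n\to1$ in $L^1$ be probability densities, and let $\eps_nj_n$ be a flux for $(f_n-1)\mu$ with $j_n\to j$ in $L^p$. We claim that
$$\eps_n^{-1}\W_p(f_n\mu,\mu)\to N_p(j).$$
For $p=1$ the left side equals $N_1(j_n)$. For $p>1$, the Hahn--Banach theorem gives a divergence-free $v$ with $\|j+v\|_{L^p}=N_p(j)$. Applying \eqref{BB} to $\eps_n(j_n+v)$ and using dominated convergence, we get $\limsup\eps_n^{-1}\W_p\le N_p(j)$. In particular $\W_p=O(\eps_n)$. Lemma \ref{tr}(2) then gives
$$\mu(\ip j{\nabla\phi})\le\|\nabla\phi\|_{L^{p'}}\liminf_n\eps_n^{-1}\W_p(f_n\mu,\mu),\qquad\phi\in C^2(M).$$
Such $\phi$ are dense in $W^{1,p'}(M)$, which proves the claim.
\end{proof}

\section{Proof of Theorem \ref{TC}}

Let $d=4$, and put
$$\zeta=\frac{\sqrt{8\pi^2}}{\gamma_4(T)}(\mu_T-\mu),\qquad\tilde J=\frac{\sqrt{8\pi^2}}{\gamma_4(T)}J_r .$$
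The time $t\in[0,1]$ of $B$ will correspond to the length scale $r^t$, and $\theta$ to the direction of a frequency. Elements of $\mathcal S_\perp$ will produce divergence-free fields, and elements of $\mathcal S_\parallel$ will produce gradients. We start with the duality between these spaces; compare \cite[Section 2.1]{AGGT}.

\begin{lem}\label{dual}
We have $\kappa_p\in(0,\infty)$ and $\kappa_2=1$. There is $Y_*$ with $\|Y_*\|_{p'}\le1$ and $\E[G\cdot Y_*]=\kappa_p$ that belongs to the closure of $\mathcal S_\parallel$ in $L^k$, where $k=p'$ if $p>1$ and $k=4$ if $p=1$.
\end{lem}

\begin{proof}
We have $\E|G|^2=1$ and $G\perp\mathcal S_\perp$, so $\kappa_2=1$. Let $G_t=B_{[0,t]}(\theta)$, and let $\tau$ be the minimum of $1$ and the exit time of $G_t$ from the unit ball. Then $\E[G_\tau\cdot(G+U)]=\E\tau$ for $U\in\mathcal S_\perp$. Hence $\|G\|_p\ge\kappa_p\ge\E\tau>0$.

By the Hahn--Banach theorem there is a function $Y_*$ of $B$ with $\|Y_*\|_{p'}\le1$ and $\E[G\cdot Y_*]=\kappa_p$ that annihilates $\mathcal S_\perp$. Replacing it by $(Y_*(B)-Y_*(-B))/2$ preserves these properties and makes it centered. By martingale representation and BDG, $Y_*=\int_0^1\d B_t(y_t)$, where $y_t$ is predictable and $(\int_0^1\varsigma(|y_t|^2)\d t)^{1/2}\in L^k$. Testing against \eqref{elem} with $y\perp\theta$ gives $\E[F\int_I\varsigma(y_t\cdot y)\d t]=0$. Hence $y_t(\theta)\parallel\theta$ a.e. Approximating $y_t$ by elementary integrands parallel to $\theta$, and using BDG again, completes the proof.
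\end{proof}

We next construct an approximate copy of $B$ at each point of $O$. Let $n\in\{1,2,3\}$, let $m\in C^\infty(S^3)$ satisfy $m(-\theta)=(-1)^nm(\theta)$, and let $I=[s,t]\subset[0,1]$. Define a real kernel on $\R^4$ by its Fourier transform
$$\widehat K_{n,m,I}(\xi)=-({\rm i}|\xi|)^{-n}\,m(\xi/|\xi|)\big(\e^{-r^{2t}|\xi|^2}-\e^{-r^{2s}|\xi|^2}\big).$$
Then
\begin{equation}\label{alg}
\partial_jK_{2,m,I}=K_{1,\theta_jm,I},\qquad\Delta K_{3,m,I}=K_{1,m,I},\qquad K_{1,\theta,[0,1]}=\int_{r^2}^1\nabla g_\tau\,\d\tau .
\end{equation}
The dyadic piece at frequency $\lambda$ contributes to $|\nabla^jK_{n,m,I}(z)|$ at most
$$C_N\lambda^{4-n+j}(1\wedge\lambda r^s)^2\big(1+\lambda(|z|+r^t)\big)^{-N}$$
for every $N$. Summing over $\lambda$ gives
\begin{equation}\label{ker}
|\nabla^jK_{n,m,I}(z)|\les(|z|+r^t)^{n-4-j}(1+|z|/r^s)^{-2}.
\end{equation}

For $x\in O$ and a kernel $K$, define $K^x(\exp_x(-z))=\eta(x,z)K(z)$, and extend $K^x$ by zero. Here $\eta$ is a fixed smooth cutoff that equals $1$ near $z=0$ and keeps the support inside an interior normal neighborhood of $x$. For smooth odd $a$ and smooth even $b$, set
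$$B^T_I(a)(x)=\e^{-V(x)/2}\zeta(K^x_{1,a,I}),\qquad A^T_I(b)(x)=\e^{-V(x)/2}\zeta(K^x_{2,b,I}).$$
If $y=\exp_x(-z)$ is held fixed, the derivative of $z$ in the direction $e_j(x)$ is the $j$-th unit vector plus $O(|z|)$. Hence
$$e_jK^x=(\partial_jK)^x+O(|z||\nabla K|+|K|),$$
where $e_j$ acts on $x$. So \eqref{four}, \eqref{alg} and \eqref{ker} give, locally uniformly in $x\in O$,
\begin{equation}\label{AB}
\begin{gathered}
\|\nabla^jB_I^T(a)\|_k\les r^{-jt}\quad(j=0,1,2),\qquad\|\nabla^2A_I^T(b)\|_k\les r^{-t},\\
\|A_I^T(b)\|_k\les\frac{r^s}{\sqrt{\log T}}\quad(s<1),\qquad\|e_jA_I^T(b)-B_I^T(\theta_jb)\|_k\les\frac1{\sqrt{\log T}} .
\end{gathered}
\end{equation}

\begin{lem}\label{clt}
For distinct $x,x'\in O$, the pair $(B^T(x),B^T(x'))$ converges in finite-dimensional distributions to two independent copies of $B$. Moreover,
$$\big\|\tilde J(x)-\e^{-V(x)/2}B^T_{[0,1]}(\theta)(x)\big\|_k\to0 .$$
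\end{lem}

\begin{proof}
Let $w=K_{3,a,I}$. In normal coordinates, \eqref{alg} and \eqref{ker} give
$$Lw^x=K^x_{1,a,I}+O((\rho_x+r)^{-2}),\qquad\|w^x\|_\infty\les r^{-1}\le\sqrt T .$$
Also $\mu(Lw^x)=0$. By \eqref{four} and It\^o's formula, $\zeta(K^x_{1,a,I})$ is therefore equal, up to $o(1)$ in $L^k(\P)$, to the terminal value of a continuous martingale. For two such martingales, associated with $(w,x)$ and $(w',x')$ where $w'=K_{3,a',I'}$, the covariation is
$$\frac{16\pi^2}{\log T}\,\mu_T(h),\qquad h=\ip{\nabla w^x}{\nabla(w')^{x'}}.$$
Since $|h|\les(\rho_x+r)^{-4}+(\rho_{x'}+r)^{-4}$, \eqref{four} gives $\|(\mu_T-\mu)(h)\|_k\les1$. If $x\ne x'$, then $\mu(|h|)\les1$. If $x=x'$, then \eqref{ker} and Plancherel's theorem give
$$\mu(h)=\e^{V(x)}\int_{\R^4}\nabla w\cdot\nabla w'\,\d z+O(1)=\frac{\e^{V(x)}}{8\pi^2}\,\varsigma(aa')\,|I\cap I'|\log\frac1r+O(1).$$
As $\log(1/r)\sim\frac12\log T$, the first assertion follows from the martingale central limit theorem.

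By \eqref{H1}--\eqref{H3} and \eqref{alg}, for each $\eps>0$ there is $C_\eps$ such that
$$\Big|\int_{r^2}^\infty\nabla_x\hat p_t(x,\cdot)\,\d t-\e^{-V(x)}K^x_{1,\theta,[0,1]}\Big|\le\eps(\rho_x+r)^{-3}+C_\eps .$$
The second assertion now follows from \eqref{four}.
\end{proof}

For $U\in\mathcal S_\perp\cup\mathcal S_\parallel$, fix a representation as a sum of elementary integrals. Let $U^T(x)\in T_xM$ be obtained by substituting $B^T(x)$ for $B$. Let $\chi\in C_c^\infty(O;[0,1])$, and let $\Psi$ be continuous with polynomial growth. Then
\begin{equation}\label{lln}
\int_M\Psi\big(x,\tilde J,\chi U^T\big)\d\mu\to\int_M\E\,\Psi\big(x,\e^{-V/2}G,\chi U\big)\d\mu\quad\text{in }L^2(\P).
\end{equation}
Indeed, Lemma \ref{clt} and dominated convergence give the convergence of the first two moments. The required domination comes from \eqref{Jr} and \eqref{AB}.

\begin{lem}\label{real}
Let $\chi$ be as above, and let $\varpi\in C^2(M)$.
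\begin{enumerate}
\item[$(1)$] For $Y\in\mathcal S_\parallel$ there are $t<1$ and random $\phi_T\in C^2(M)$, supported in ${\rm supp}\,\chi$, such that
$$\tn{\phi_T}_k+\tn{\nabla\phi_T-\chi\varpi Y^T}_k\to0,\qquad\tn{\nabla^2\phi_T}_k\les r^{-t}.$$
\item[$(2)$] For $U\in\mathcal S_\perp$ there are random divergence-free fields $v_T$ with $\tn{v_T-\chi\varpi U^T}_k\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
By linearity, it suffices to consider one elementary integral \eqref{elem}. Put
$$H=\chi\varpi F\big(B^T_{I_1}(a_1),\dots,B^T_{I_n}(a_n)\big).$$
Since $I_i\subset[0,s]$, \eqref{AB} gives $\tn{\nabla^jH}_k\les r^{-js}$ for $j\le2$. Thus, for smooth even $b$,
\begin{equation}\label{prod}
\tn{HA^T_I(b)}_k+\tn{e_j(HA^T_I(b))-HB_I^T(\theta_jb)}_k\les(\log T)^{-1/2},
\end{equation}
and $\tn{\nabla^2(HA^T_I(b))}_k\les r^{-t}$.

For (1), write $y=\theta b$ and take $\phi_T=HA_I^T(b)$.

For (2), put $b_{ji}=\theta_jy_i-\theta_iy_j$. These functions are even and antisymmetric in $i,j$, and $\sum_j\theta_jb_{ji}=y_i$. Define
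$$\Omega=\sum_{i,j}HA_I^T(b_{ji})\,e_j\otimes e_i,\qquad v_T=\e^{-V}{\rm div}(\e^V\Omega),$$
with the divergence taken in the first index. Since $\Omega$ is antisymmetric and compactly supported in $O$, we have $\mu(\ip{v_T}{\nabla\phi})=-\mu(\ip\Omega{\nabla^2\phi})=0$ for smooth $\phi$. So $v_T$ is divergence free. Its $i$-th component is $\sum_je_j(HA^T_I(b_{ji}))+O(|\Omega|)$, and \eqref{prod} gives the claim.
\end{proof}

For $p=1$ we need a simple case of M\"uller's truncation theorem \cite{Mu}.

\begin{lem}\label{trunc}
Let $M_0\subset O$ be compact and $\eps\in(0,1)$. There are $s,C>0$ with the following property. For every $\phi\in C^1(M)$ supported in $M_0$ with $\|\phi\|_\infty\le s$, there is a $(1+\eps)$-Lipschitz function $\tilde\phi$ such that
$$\mu(\phi\ne\tilde\phi)\le C\mu\big((|\nabla\phi|-1)^+\big).$$
\end{lem}

\begin{proof}
Let $h=(|\nabla\phi|-1)^+$, and let $h^*$ be its Hardy--Littlewood maximal function. Take $x\in M_0$ and $\rho(x,y)\le2s$. In normal coordinates at $x$, consider the broken lines from $x$ to $y$ whose vertex lies within $\eps\rho(x,y)/10$ of the midpoint. For small $s$ their lengths are at most $(1+\eps/2)\rho(x,y)$. Integrating $|\nabla\phi|\le1+h$ along them and averaging over the vertex, we get
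$$|\phi(x)-\phi(y)|\le\rho(x,y)\big\{1+\eps/2+C'(h^*(x)+h^*(y))\big\}.$$
This also holds if $\rho(x,y)>2s$, or if neither point lies in $M_0$. Hence $\phi$ is $(1+\eps)$-Lipschitz on $\{h^*\le\eps/4C'\}$. Let $\tilde\phi$ be its McShane extension from this set, and apply the weak $(1,1)$ maximal inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TC}]
Let $w_T=\sqrt{8\pi^2}\,\gamma_4(T)^{-1}\W_p(\mu_{T,r},\mu)$. All limits below are in probability.

(a) \emph{Upper bound.} Take $U\in\mathcal S_\perp$, and let $v_T$ be given by Lemma \ref{real}(2) with $\varpi=\e^{-V/2}$. By \eqref{BB} and H\"older's inequality,
$$w_T\le\|\tilde J+v_T\|_{L^p}+\|\tilde J+v_T\|_{L^{2p}}\int_0^1\big\|(1-\tau+\tau f_r)^{-1/p'}-1\big\|_{L^{2p}}\d\tau .$$
The integral tends to zero, because $f_r\to1$ in $L^1$ and the integrand is at most $(1-\tau)^{-1/p'}$. By \eqref{lln}, the right side converges to
$$\Big(\int_M\e^{-pV/2}\,\E|G+\chi U|^p\,\d\mu\Big)^{1/p}.$$
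Let $\chi\uparrow1$ on $O$ and minimize over $U$ to get the upper bound.

(b) \emph{Lower bound for $p>1$.} Take $Y\in\mathcal S_\parallel$, and let $\phi_T$ be given by Lemma \ref{real}(1) with $\varpi=\e^{(1-p)V/2}$. By \eqref{lln},
\begin{equation}\label{pair}
\mu(\ip{\tilde J}{\nabla\phi_T})\to\E[G\cdot Y]\,\mu(\chi\e^{-pV/2}),
\end{equation}
and $\|\nabla\phi_T\|_{L^{p'}}\to\|Y\|_{p'}\,\mu(\chi^{p'}\e^{-pV/2})^{1/p'}$.

Let $\alpha=\frac12\wedge(p-1)$. Choose $k$ so large that $\beta=\alpha+4/k$ satisfies $\beta<1$ and $t\beta<\alpha$. The Gagliardo--Nirenberg inequality gives
$$\big[|\nabla\phi_T|\big]_\alpha\les\|\nabla\phi_T\|_{L^k}^{1-\beta}\|\nabla\phi_T\|_{W^{1,k}}^\beta=O_\P(r^{-t\beta})=o_\P(\gamma_4(T)^{-\alpha}).$$
So Lemma \ref{tr}(2) and Theorem \ref{TU} yield
$$\mu(\ip{\tilde J}{\nabla\phi_T})\le\big(\|\nabla\phi_T\|_{L^{p'}}+o_\P(1)\big)w_T .$$
Letting $T\to\infty$, then $Y\to Y_*$ as in Lemma \ref{dual}, and then $\chi\uparrow1$, we get the lower bound.

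(c) \emph{Lower bound for $p=1$.} Take $\phi_T$ as in (b), now with $\varpi=1$, so that \eqref{pair} still holds. By the Gagliardo--Nirenberg inequality, $\|\phi_T\|_\infty\to0$. Hence Lemma \ref{trunc} applies with probability tending to one. We have $\nabla\tilde\phi_T=\nabla\phi_T$ a.e.\ on $\{\tilde\phi_T=\phi_T\}$, so Kantorovich duality gives
$$(1+\eps)w_T\ge\mu(\ip{\tilde J}{\nabla\phi_T})-C\|\tilde J\|_{L^4}\big(2+\|\nabla\phi_T\|_{L^4}\big)\mu\big((|\nabla\phi_T|-1)^+\big)^{1/2}.$$
By \eqref{lln}, the right side converges to a number that is at least
$$\E[G\cdot Y]\,\mu(\chi\e^{-V/2})-C'(2+\|Y\|_4)\big(\E(|Y|-1)^+\big)^{1/2},$$
where $C'$ does not depend on $Y$. Let $Y\to Y_*$ in $L^4$. The last term vanishes, because $|Y_*|\le1$. Finally let $\eps\to0$ and $\chi\uparrow1$.
\end{proof}

\section{Proof of Theorem \ref{TH}}

Let $d\ge5$ and $\ell=T^{-1/(d-2)}$. It suffices to prove the theorem along a subsequence of any given sequence, so we may assume that $\nu_T$ converges weakly to some $\nu_\infty$. For $x\in O$, put
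$$\ell_x=\ell\,\e^{-V(x)/(d-2)},\qquad m_x=\e^{V(x)}\ell_x^d=\ell_x^2/T,\qquad\Phi_x(z)=\exp_x(\ell_xz).$$
Let $\xi_T^x=m_x^{-1}(\Phi_x^{-1})_\#\mu_T$, where $\mu_T$ is restricted to a fixed normal neighborhood of $x$. The same rescaling of $\mu$ converges to Lebesgue measure.

\begin{lem}\label{loc}
If $x\in O$ and $\nu_\infty(\{x\})=0$, then $\xi_T^x\to\I$ in law for the vague topology.
\end{lem}

\begin{proof}
Let $0\le f\in C_c(\R^d)$ and $h=\ell_x^{-2}f\circ\Phi_x^{-1}$. Then $\xi_T^x(f)=\int_0^Th(X_t)\d t$ and $T\mu(h)\to\int f$. Since $\Gamma h\les(1+\rho(x,\cdot)/\ell)^{2-d}$, we have $\|\Gamma h\|_\infty\les1$ and $\nu_T(\Gamma h)\to0$. By the Markov property,
$$\frac1{n!}\E\,\xi_T^x(f)^n=\int_{t_1+\dots+t_n\le T}\nu_T\big(P_{t_1}hP_{t_2}h\cdots P_{t_n}h\big)\,\d t_1\cdots\d t_n,$$
where $h$ acts by multiplication. Write $P_t=\mu+\mathcal R_t$ and expand the product. Terms starting with $\mathcal R_{t_1}$ are $O(\nu_T(\Gamma h))$, so they vanish in the limit.

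Consider a term that starts with $\mu$ and contains $m$ factors $\mu$. By \eqref{H2}, the times attached to the factors $\mathcal R_t$ may be restricted to $[0,\sqrt T]$. Integration over the other $m$ times then gives $(1+o(1))T^m/m!$. Up to $o(1)$, the term is therefore $1/m!$ times a product of $m$ blocks
$$T\mu\big(h(\mathcal Rh)^{j-1}1\big),\qquad\mathcal R=\int_0^\infty\mathcal R_t\,\d t .$$
By \eqref{H1}--\eqref{H3}, the rescaled kernel $\e^{V(x)}\ell_x^{d-2}\mathcal R(\Phi_xz,\Phi_xz')$ tends to $\mathsf g(z-z')$ and is $O(|z-z'|^{2-d})$. So each block tends to $b_j(f)$, and
$$\frac1{n!}\E\,\xi_T^x(f)^n\to\sum_{m=1}^n\frac1{m!}\sum_{j_1+\dots+j_m=n}b_{j_1}(f)\cdots b_{j_m}(f)=\frac1{n!}\E\,\I(f)^n .$$
By \eqref{lap}, these moments determine the law.
\end{proof}

The next lemma is the main step. For $R\ge1$, write $g^R=g_{R^2}$ and define the cost in a Gaussian window by
$$F_R(\xi)=\W_p^p\big(g^R\xi,\ \xi(g^R)\,g^R\d z\big).$$

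\begin{lem}\label{key}
If $c_{d,p}<\infty$, then $\E\,(F_R(\I)-c_{d,p})^+\to0$ as $R\to\infty$.
\end{lem}

\begin{proof}
Take a stationary coupling $\Pi$ of cost $c<\infty$. It suffices to prove the assertion with $c$ in place of $c_{d,p}$.

(a) \emph{Reduction to an ergodic, centered coupling.} First reflect $\Pi$ through the origin with probability $1/2$. Then replace it by its conditional expectation given its first marginal $\xi$. The result is again a stationary coupling of cost $c$, and its displacement law $\mathsf q$ is symmetric. It is a translation-equivariant function of $\xi$, hence ergodic. Disintegrate it as $\Pi=\pi_y(\d z)\,\d y$. The mean displacement
$$D(y)=\int(z-y)\,\pi_y(\d z)$$
is stationary, ergodic and centered, and $\E\int_{[0,1]^d}|D|^p\le c$.

(b) \emph{Localization.} Put
$$u(y)=\int_{|z-y|\le R}g^R(z)\,\pi_y(\d z),\qquad\beta=\Big(u(y)+g^R(y)\int_{|z-y'|>R}g^R(z)\,\Pi(\d z,\d y')\Big)\d y .$$
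The measure $\beta$ has mass $\bar\xi:=\xi(g^R)$. To transport $g^R\xi$ to $\beta$, use $g^R(z)\Pi$ on $\{|z-y|\le R\}$, and spread the remaining mass according to $g^R$. This gives
$$\W_p^p(g^R\xi,\beta)\le\int g^R(z)|z-y|^p\,\d\Pi+C\int_{|z-y|>R}(|z|+R)^pg^R(z)\,\d\Pi .$$
The first term tends to $c$ in $L^1(\P)$ by the mean ergodic theorem. By \eqref{camp}, the mean of the second is $O(R^p\mathsf q(|a|>R))$, which tends to zero.

(c) \emph{Repairing the second marginal.} Let $\mathsf n=g_1(w)\d w$ and
$$H_R(w)=R\Big(\frac{u(Rw)}{g^R(Rw)}-1\Big).$$
In the variable $w=y/R$, the measure $\beta-\bar\xi g^R\d y$ has density $H_R/R$ plus a constant with respect to $\mathsf n$. Lemma \ref{tr}(1) and scaling therefore give
\begin{equation}\label{rep}
\W_p(\beta,\bar\xi g^R\d y)\le p\,\bar\xi^{-1/p'}S_R,\qquad S_R=\sup_{\phi\in\mathcal K}\mathsf n(H_R\phi).
\end{equation}
Here $\mathcal K$ is the set of bounded Lipschitz $\phi$ with $\mathsf n(\phi)=0$ and $\|\nabla\phi\|_{L^{p'}(\mathsf n)}\le1$. We claim that $S_R\to0$ in $L^p(\P)$.

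By the definition of $u$,
\begin{gather*}
H_R(w)=-\tfrac12w\cdot D(Rw)+\int\Psi_R(w,z-Rw)\,\pi_{Rw}(\d z),\\
\Psi_R(w,a)=R\Big(1_{\{|a|\le R\}}\e^{-\frac{w\cdot a}{2R}-\frac{|a|^2}{4R^2}}-1\Big)+\tfrac12w\cdot a .
\end{gather*}
We have $\Psi_R\to0$ pointwise and $|\Psi_R(w,a)|\le C\e^{|w|}|a|$. By Jensen's inequality, \eqref{camp} and dominated convergence, $\e^{|w|}\int\Psi_R\,\d\pi_{Rw}\to0$ in $L^p(\P\times\mathsf n)$. Consequently $\tilde H_R=\e^{|w|}H_R$ is bounded in $L^p(\P\times\mathsf n)$. Moreover, the mean ergodic theorem for $D$ gives
$$\mathsf n(\tilde H_R\psi)\to0\quad\text{in }L^p(\P),\qquad\psi\in C_c(\R^d).$$

The set $\e^{-|w|}\mathcal K$ is totally bounded in $L^{p'}(\mathsf n)$. For $p>1$ this follows from the Gaussian $L^{p'}$ Poincar\'e inequality and Rellich's theorem on balls. For $p=1$ it follows from $|\phi|\le C(1+|w|)$ and the Arzel\`a--Ascoli theorem. In both cases the factor $\e^{-|w|}$ controls the tails. So for every $\eps>0$ the set has a finite $\eps$-net $\{\psi_i\}\subset C_c(\R^d)$, and
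$$S_R\le\eps\|\tilde H_R\|_{L^p(\mathsf n)}+\max_i|\mathsf n(\tilde H_R\psi_i)| .$$
This proves the claim.

(d) By (b), (c) and the triangle inequality, $\E[(F_R(\xi)-c)^+1_{\{\bar\xi\ge1/2\}}]\to0$. Since $b_1(g^R)=1$ and $b_n(g^R)\le(CR^{2-d})^{n-1}$, applying \eqref{lap} to a small negative multiple of $R^{d-2}g^R$ gives
$$\P(\bar\xi<1/2)\le\e^{-R^{d-2}/C}.$$
Transport through the origin gives $\|F_R(\xi)\|_2\le CR^p$. So the event $\{\bar\xi<1/2\}$ is negligible by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH}]
Let $Y_T=\ell^{-p}\W_p^p(\mu_T,\mu)$ and $c_*=c_{d,p}\,\mu(\e^{-pV/(d-2)})$.

(a) \emph{Lower bound.} We show that $\liminf\E Y_T\ge c_*$. Pass to a subsequence along which $\E Y_T$ tends to its lower limit $A$, which is finite by Theorem \ref{TU}. Let $0\ne\chi\in C_c(O;[0,1])$ and $\varpi=\chi\e^{-pV/(d-2)}$. Let $x$ be a random point with law $\varpi\mu/\mu(\varpi)$, independent of the process. Choose an optimal coupling $\pi_T$ of $\mu_T$ and $\mu$ measurably, and put
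$$\Pi_T^x=m_x^{-1}(\Phi_x^{-1}\times\Phi_x^{-1})_\#\pi_T,$$
again after restriction to a normal neighborhood of $x$. Since the second marginals are locally bounded, the laws of $(\Pi_T^x,\xi_T^x)$ are tight, by Lemma \ref{loc}. Let $(\Pi,\xi)$ be a limit point. Then $\xi$ has the law of $\I$.

Let $0\le\psi\in C_c(\R^d)$. We have $\ell_x^{-p}\varpi(x)\le\ell^{-p}$, and the change of variables $x\mapsto\Phi_x^{-1}(y)$ has Jacobian $(1+o(1))\ell_y^{-d}$ on the relevant region. Hence
$$\sup_{y\in M}\int m_x^{-1}\psi(\Phi_x^{-1}y)\,\ell_x^{-p}\varpi(x)\,\mu(\d x)\le\ell^{-p}\Big(\int\psi+o(1)\Big).$$
By Fubini's theorem, for $i=1,2$,
\begin{equation}\label{avg}
\limsup_{T\to\infty}\E\int m_x^{-1}\psi(\Phi_x^{-1}y_i)\Big(\frac{\rho(y_1,y_2)}{\ell_x}\Big)^p\pi_T(\d y_1,\d y_2)\le\frac A{\mu(\varpi)}\int\psi .
\end{equation}
In rescaled coordinates, pairs with one end in a fixed compact set and length greater than $N$ thus have mean mass $O(N^{-p})$. No mass is therefore lost in the limit, and the marginals of $\Pi$ are $\xi$ and Lebesgue measure.

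To check stationarity, fix $a\in\R^d$ and let $x'=\Phi_x(a)$. The map $x\mapsto x'$ tends to the identity in $C^1$ near ${\rm supp}\,\chi$. So the law of $x'$ tends to that of $x$ in total variation, and $\Pi_T^{x'}$ has the same limit in law as $\Pi_T^x$. On the other hand, $m_{x'}/m_x\to1$ and $\Phi_{x'}^{-1}\circ\Phi_x(z)\to z-a$ locally uniformly. So this limit is also the translate of $\Pi$ by $-a$.

Thus $\Pi$ is a stationary coupling. By \eqref{avg} and Fatou's lemma, its cost is at most $A/\mu(\varpi)$. Letting $\chi\uparrow1$ gives $c_*\le A$. In particular, $c_{d,p}<\infty$.

(b) \emph{Upper bound.} Fix $\Lambda\ge1$, let $s=\Lambda\ell$, and put $h_x=\hat p_{s^2}(x,\cdot)$. Then
$$\mu_T=\int_M(h_x\mu_T)\,\mu(\d x),\qquad\mu_{T,\sqrt2s}=\int_M\big(f_s(x)h_x\mu\big)\,\mu(\d x).$$
By the convexity of $\W_p^p$,
\begin{equation}\label{conv}
\W_p^p(\mu_T,\mu_{T,\sqrt2s})\le\int_M\Theta_T(x)\,\mu(\d x),\qquad\Theta_T(x)=\W_p^p\big(h_x\mu_T,\ f_s(x)h_x\mu\big).
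\end{equation}
Transporting through $x$, and using \eqref{H1} and \eqref{bump} with $\delta_s\le1$, we get $\sup_x\|\Theta_T(x)\|_2\les s^p$. The same estimates give
$$\lim_{N\to\infty}\sup_T\E\int_{\rho(x,\cdot)>Ns}\big(1+\rho(x,\cdot)/s\big)^ph_x\,\d(\mu_T+\mu)=0 .$$
For $x\in O$, \eqref{H3} shows that $m_xh_x\circ\Phi_x\to g^{R_x}$ locally uniformly, where $R_x=\Lambda\e^{V(x)/(d-2)}$. The rescaled distance converges locally uniformly to the Euclidean distance. Also, $\W_p$ is continuous under weak convergence together with convergence of $p$-th moments. Lemma \ref{loc} and the tail estimate therefore imply that $\ell_x^{-p}\Theta_T(x)\to F_{R_x}(\I)$ in law for $\mu$-a.e.\ $x$. By dominated convergence,
$$\limsup_{T\to\infty}\E\Big(\ell^{-p}\int_M\Theta_T\,\d\mu-c_*\Big)^+\le\int_M\e^{-pV/(d-2)}\,\E\big(F_{R_x}(\I)-c_{d,p}\big)^+\mu(\d x).$$
By Lemma \ref{key}, the right side tends to zero as $\Lambda\to\infty$. Meanwhile, \eqref{BB} and \eqref{large} give
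$$\ell^{-1}\|\W_p(\mu_{T,\sqrt2s},\mu)\|_p\les\Lambda^{2-d/2},$$
with a constant independent of $\Lambda$. This also tends to zero as $\Lambda\to\infty$. Combining these facts with \eqref{conv} and the triangle inequality, we conclude that $\E(Y_T-c_*)^+\to0$.

(c) Steps (a) and (b) give $\E|Y_T-c_*|=2\E(Y_T-c_*)^++c_*-\E Y_T\to0$.

Finally, let $0\le f\in C_c^1(\R^d)$ with $f\ne0$. Applying \eqref{camp} to any stationary coupling gives
$$\E\Big|\I(f)-\int f\Big|\le\int|\nabla f|\,\d z\int|a|\,\mathsf q(\d a).$$
The left side is positive, since $\I(f)$ has variance $2b_2(f)>0$. Hence $c_{d,p}>0$.
\end{proof}

\begin{rem}\label{cube}
Let $Q_n=[0,n]^d$. In our normalization of the generator, the constant of \cite{MT} is
$$\bar c=\lim_{n\to\infty}n^{-d}\,\E\,\W_p^p\big(\I|_{Q_n},\ n^{-d}\I(Q_n)\,\d z|_{Q_n}\big).$$
We have $\bar c=c_{d,p}$. Indeed, \cite[Theorem 1.2]{MT} and Theorem \ref{TH} on the torus give $c_{d,p}\le\bar c$.

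For the converse, apply step (b) with $M$, $\hat p_t$, $\mu_T$ and $s$ replaced by $Q_n$, its Neumann heat kernel, $\I|_{Q_n}$ and $R$. The local cost at $x$ has mean $O(R^p)$. By the method of images, this mean tends to $\E F_R(\I)$ as ${\rm dist}(x,\partial Q_n)\to\infty$. By \eqref{lap}, the $j$-th cumulant of $\I(h)$ is at most $j!\,\|\mathsf g*|h|\|_\infty^{j-1}\int|h|$ in absolute value. This replaces \eqref{bump}, and bounds the pointwise $L^k(\P)$ norms of the flux by $CR^{2-d/2}$, uniformly in $n$. As in Lemma \ref{key}(d), the event $\I(Q_n)<n^d/2$ has probability at most $\e^{-n^{d-2}/C}$ and is negligible. Hence
$$\bar c^{\,1/p}\le\big(\E F_R(\I)\big)^{1/p}+CR^{2-d/2}.$$
Letting $R\to\infty$ and using Lemma \ref{key} gives $\bar c\le c_{d,p}$.
\end{rem}

\end{document}
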